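\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand\BR{\mathbb{R}}
\newcommand\BC{\mathbb{C}}
\newcommand\BZ{\mathbb{Z}}
\newcommand\CC{\mathcal{C}}
\newcommand\vep{\varepsilon}
\newcommand\vph{\varphi}
\newcommand\pl{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\arccot}{arccot}

\begin{document}

\title[Singularities with supercritical phase]{Singularities of entire Lagrangian mean curvature flows with supercritical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Supercritical phase guarantees regularity for the special Lagrangian equation. We prove that it does not do so for the Lagrangian mean curvature flow. In every dimension $n\ge2$ there is a smooth entire Lagrangian graph, with bounded geometry and uniformly supercritical phase, whose curvature blows up in finite time. In dimension two the singular behavior is stable under perturbation, and it occurs arbitrarily $C^1$-close to any given supercritical potential. The construction is local, so it also produces an open set of singular almost calibrated flows in the Hamiltonian isotopy class of every special Lagrangian in a compact Calabi--Yau surface.
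\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a function on $\BR^n$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $D^2u$. The graph $L_u$ of $Du$ is a Lagrangian submanifold of $\BC^n$, with phase $\theta=\sum_i\arctan\lambda_i$. While the mean curvature flow of $L_u$ remains a graph, it is governed by
\begin{equation}\label{flow}
\frac{\pl u}{\pl t}=\sum_{i=1}^n\arctan\lambda_i .
\end{equation}
The basic problem is to decide which potentials flow smoothly for all time. This is known for convex potentials, for Hessians of norm at most slightly more than one, and for phase at least $(n-1)\pi/2$ \cite{SW,CCH,CCY}. Tsai, Tsui and Wang \cite{TTW} proved it for potentials with bounded Hessian which are two-convex, meaning that
\begin{equation}\label{twoconvex}
\lambda_i+\lambda_j\ge0\quad\text{and}\quad 1+\lambda_i\lambda_j\ge0\qquad(i\ne j).
\end{equation}
Lee and Wang \cite{LW} recently obtained long-time existence for classes of submanifolds defined by the second inequality alone.

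The elliptic theory suggests a different hypothesis, that the phase be \emph{supercritical}:
\begin{equation}\label{super}
\inf\theta>(n-2)\frac\pi2 .
\end{equation}
In this range the level sets of the operator are convex, entire special Lagrangian graphs are planes \cite{Y}, and interior Hessian estimates hold \cite{WY}. See \cite{BSWY} for estimates on solitons. Condition \eqref{super} is preserved by the flow, and it implies the first inequality in \eqref{twoconvex}. For $n=2$ and bounded Hessian it says that $\inf\Delta u>0$.

Our main result is that \eqref{super} does not give long-time existence. The failure is geometric: the curvature of the submanifold blows up, so no change of graphical coordinates can continue the flow. Call a smooth potential \emph{tame} if each of its derivatives of order at least two is bounded. The graph of a tame potential has a unique maximal mean curvature flow with curvature bounded on compact time intervals \cite{CY}. We call this flow \emph{singular} if its lifespan is finite, in which case its curvature is unbounded.

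\begin{thm}\label{thmA}
For every $n\ge2$ there is a tame potential $u_0$ on $\BR^n$ which satisfies \eqref{super} and whose mean curvature flow is singular.

When $n=2$, let $v$ be any tame potential satisfying \eqref{super}, and let $\delta>0$. Then $u_0$ can be chosen so that $u_0=v$ outside $B_\delta(0)$ and $\|u_0-v\|_{C^1}<\delta$. Moreover, the flow of every tame potential sufficiently close to $u_0$ in $C^2(B_\delta(0))$ becomes singular before time $\delta$.
\end{thm}

In particular, the second inequality in \eqref{twoconvex} cannot be dropped in any dimension. Under the hypotheses of \cite{TTW}, only a bound on the Hessian is required. With \eqref{super} in place of \eqref{twoconvex}, even short-time existence fails in that generality.

\begin{thm}\label{thmB}
There is a smooth function $u_0$ on $\BR^2$, with bounded Hessian and satisfying \eqref{super}, such that for no $t_0>0$ is $L_{u_0}$ the initial surface of a smooth proper Lagrangian mean curvature flow $\BR^2\times[0,t_0]\to\BC^2$ with bounded phase. In particular, \eqref{flow} has no solution in $C^\infty(\BR^2\times[0,t_0])$ with initial value $u_0$.
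\end{thm}

The same construction applies in the compact case. A Lagrangian is \emph{almost calibrated} if its phase has oscillation less than $\pi$.

\begin{thm}\label{thmC}
Let $S$ be a closed connected embedded special Lagrangian in a compact Calabi--Yau surface. There is an embedded almost calibrated Lagrangian $L$, Hamiltonian isotopic to $S$ and equal to $S$ outside an arbitrarily small ball, whose mean curvature flow develops a finite-time singularity. The same holds for the flow of the graph over $L$ of $d\psi$, for every sufficiently $C^2$-small function $\psi$ on $L$.
\end{thm}

Neves \cite{N13} found singular flows in every Hamiltonian isotopy class, but his initial surfaces are not almost calibrated. The singular flows in \cite{N07,LO2,SS} do not start from entire graphs, and the singularities studied in \cite{LSS2,Sz} are neck pinches. Theorem~\ref{thmC} places no restriction on the genus of $S$. In suitable tori and K3 surfaces its examples satisfy the stability hypothesis of the Thomas--Yau flow conjecture \cite[Conjecture 7.3]{TY}; see Section~\ref{sec:cy}. This contrasts with the circle-invariant case, where that conjecture holds \cite{LO1}.

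Here is the idea. Along a long segment, our initial surface is close to two planes which meet in a line. Their angle and their relative action vary slowly with the position $c$ on the segment. A cross-section is a pair of lines. Under the flow it either stays a pair of lines, or opens into a self-expanding curve at a time $T(c)$ determined by the action. We arrange that the cross-sections at one end are open from the start, and that $T$ has a valley between two hills. If the flow were smooth, continuity in $c$ would force the cross-section in the valley to be open at a late time. The maximum principle for the phase shows that it never opens.

The use of the action to detect self-expanders, and the lower area bound from a calibration, are ideas of Neves \cite{N07,N13}. Two planes meeting in a line arise in \cite{LSS1} as the blow-down of the translators of \cite{JLT}. Joyce \cite{J} predicted that these translators model the singularities of obstructed Lagrangians, and proposed to avoid them by opening necks. We expect that this is what happens here, but we do not prove it: our argument is by contradiction and does not identify the first singularity. Nor does it give arbitrarily small oscillation of the phase.

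Section~2 constructs the model potential. Section~3 contains the evolution equations and local estimates, and Section~4 classifies the limiting cross-sections. In Section~5 we show that the model has no smooth flow up to a fixed time. The three theorems are deduced in Section~6.

\section{The Model Potential}

Until Section~6 we take $n=2$. Write $z_j=x_j+iy_j$ and
\[
\omega=\sum_j dx_j\wedge dy_j,\qquad \Omega_0=dz_1\wedge dz_2,\qquad
\sigma=\sum_j(y_j\,dx_j-x_j\,dy_j).
\]
Then $d\sigma=-2\omega$. On $L_u$, the number $e^{i\theta}$ is a positive multiple of $1-\det D^2u+i\Delta u$, and $\sigma=d\beta$ with $\beta=2u-x\cdot Du$.

\subsection{Definition}
Fix an odd, piecewise polynomial $C^2$ function $g$ on $\BR$ and a number $a_1>200$ such that
\begin{gather*}
g=0\ \text{on }[0,1],\qquad g''>0\ \text{on }(1,a_1),\qquad g'=1\ \text{on }[a_1,\infty),\\
g'(10/9)=9/10,\qquad g'(200)=91/100 .
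\end{gather*}
For $c<1$ define the continuous functions
\[
A(c)=\max_{a\ge0}\,(ca-g(a)),\qquad \alpha(c)=\arccot\big(10(1-c)\big),\qquad T(c)=\frac{2A(c)}{\alpha(c)} .
\]
We have $A=T=0$ for $c\le0$. Also $A(1/2)\ge1/2$, $A(9/10)\le1$ and $A(19/20)\ge8$. Since $A$ and $\alpha$ are nondecreasing,
\begin{equation}\label{hills}
T(\tfrac12)>5,\qquad T(\tfrac9{10})<3,\qquad T(\tfrac{19}{20})>5,\qquad T<21\ \text{ on }[-1,\tfrac9{10}].
\end{equation}
Note also that $1/25<\alpha<\pi/2$ on $[-1,19/20]$.

Let $k$ be a positive integer, and let $\vep>0$ be small depending on $k$. Put $K=\vep^{-3}$ and
\[
\rho(a)=1-(ka_+)^3,\qquad h(a)=\rho(a)_+^K,\qquad f(b)=\cosh(Kb)-1,
\]
where $a_+=\max\{a,0\}$. Thus $h=1$ for $a\le0$, and $h=0$ for $a\ge1/k$. The \emph{model potential} is the $C^2$ function
\begin{equation}\label{model}
U=g(a)-5b^2+h(a)f(b)+6x_1^2,\qquad a=\frac{x_1}\vep+5x_2^2,\quad b=x_2 .
\end{equation}
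With $s=g'(a)+h'(a)f(b)\le1$, its gradient is
\begin{equation}\label{grad}
y_1=\frac s\vep+12x_1,\qquad y_2=hf'-10(1-s)b .
\end{equation}
If $s>0$, then $|a|>1$ and $g'(a)=s$. If $s=0$, then $|a|\le1$. If $s<0$, then $0<a<1/k$ and $b\ne0$, and $s=h'f$ gives
\begin{equation}\label{wake}
h|f'|=|s|\,\frac{\rho}{|\rho'|}\coth\frac{K|b|}2 .
\end{equation}

\begin{lem}\label{lem:phase}
On $\{|x_2|\le k^3+1\}$ we have $\Delta U\ge2$ and $0<\theta\le\theta_*$, where $\theta_*=\frac\pi2+\arctan12<\pi$.
\end{lem}

\begin{proof}
Let $U_0=U-6x_1^2$ and $N=\vep^{-2}+100b^2\le2\vep^{-2}$. Then
\begin{align*}
\vep^2\det D^2U_0&=(g''+h''f)\big(hf''-10(1-s)\big)-h'^2f'^2,\\
\Delta U_0&=N(g''+h''f)+hf''+20bh'f'-10(1-s).
\end{align*}
We show that $\det D^2U_0\le0$ and $\Delta U_0\ge-10$. It follows that $\Delta U\ge2$ and that the smaller eigenvalue of $D^2U$ is at most $12$, which proves the lemma.

For $a\ge1/k$ we have $h=0$ and $g''\ge0$, and both inequalities are clear. For $a\le0$ we have $h=1$, $g''\le0$ and $0\le s\le1$. Both inequalities then follow from $f''\ge K^2\ge N\sup|g''|+10$.

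Let $0<a<1/k$, so that $g=0$. Put $p=-h'/h=K|\rho'|/\rho$. We use
\[
\frac{h''}h=\Big(1-\frac1K\Big)p^2-\frac{K|\rho''|}\rho,\qquad f''=K^2(1+f),\qquad f'^2=K^2f(2+f).
\]
If $h''\ge0$, then $\det D^2U_0\le0$ because $hh''\le h'^2$ and $ff''\le f'^2$. If $h''<0$, then $(K-1)\rho'^2<|\rho''|$, which gives $(ka)^3\le1/K$. Hence $h\ge1/4$ and $p\le6kK$. Therefore $hf''\ge10+10phf=10(1-s)$, and again $\det D^2U_0\le0$.

For the Laplacian, note that $K|\rho''|/\rho\le12k^2K$ when $\rho\ge1/2$. When $\rho<1/2$ we have $|\rho'|\ge k$, so $K|\rho''|/\rho\le6p^2/K$. In both cases $h''/h\ge p^2/2-12k^2K$. Moreover
\[
20|b|\,p\,|f'|\le\tfrac14K^2(1+f)+800b^2p^2f,\qquad 10pf\le\tfrac14K^2f+p^2f .
\]
Consequently
\begin{align*}
\frac{\Delta U_0+10}h&=Nf\frac{h''}h+K^2(1+f)-20|b|\,p\,|f'|-10pf\\
&\ge\Big(\frac N2-800b^2-1\Big)p^2f+\Big(\frac{K^2}2-12k^2KN\Big)f ,
\end{align*}
which is nonnegative for small $\vep$.
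\end{proof}

\subsection{Cross-sections}
To \emph{center at $c$} means to translate the point $x=0$, $y=(c/\vep,0)$ to the origin. Balls $B_R$ and the form $\sigma$ then refer to the new coordinates. Let $\CC_c=\Pi_0\cup\Pi_\alpha$, where
\[
\Pi_0=\{x_1=x_2=0\},\qquad \Pi_\alpha=\{x_1=0,\ y_2=-10(1-c)x_2\}.
\]
These planes meet along the $y_1$-axis at the angle $\alpha=\alpha(c)$.

Suppose that $k\to\infty$, $\vep=\vep_k\to0$ and $c_k\to c\in[-1,19/20]$. Center at $c_k$, and set
\begin{equation}\label{gamma}
\gamma=\beta-\frac{c_k}\vep x_1-2A(c).
\end{equation}
This is a primitive of $\sigma$ in the centered coordinates.

\begin{lem}\label{lem:initial}
For each fixed $R$, the following hold uniformly on $L_U\cap B_R$.
\begin{enumerate}
\item[(i)] $x_1\to0$, and the distance to $\CC_c$ tends to $0$.
\item[(ii)] $\gamma+2T(c)\theta\to0$.
\item[(iii)] If $c>0$, the surface consists of two sheets, with $\det D^2U<0$ on both for large $k$. One approaches $\Pi_0$ and has $\theta\to0$. The other approaches $\Pi_\alpha$ and has $\theta\to\alpha(c)$.
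\item[(iv)] The area of $L_U\cap B_R$ is at most $CR^2$, with $C$ independent of $k$ and $\vep$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{grad}, $|s-c_k|\le13R\vep$. Hence $|a|\le a_1$, and $x_1/\vep=a-5b^2$ is bounded. We claim that
\begin{equation}\label{product}
hbf'\to0 .
\end{equation}
Since $h|f'|\le31R$ by \eqref{grad}, it suffices to treat $|b|\ge\delta$ for a fixed $\delta>0$. There $h\le31Re^{-K\delta}$. So either $h=0$, or $0<a<1/k$ and $\rho\le e^{-\delta/2}$. In the second case $|\rho'|\ge k/C_\delta$, and \eqref{wake} gives $h|f'|\le4C_\delta/k$. This proves \eqref{product}. As $hbf'=x_2(y_2+10(1-s)x_2)$, (i) follows.

For (iii), $s$ stays in a compact subset of $(0,1)$, so $|g''(a)|$ is bounded below. On the sheet $a<-1$ we have $h=1$, so $f'$ is bounded and $b\to0$. There $U_{11}\to-\infty$ and $U_{22}\to+\infty$, so $\theta\to0$. On the sheet $a>1$ we have $h=0$ and
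\[
1-\det D^2U+i\Delta U=\vep^{-2}g''(a)\big(10(1-s)+i\big)+O(1).
\]
This proves (iii).

A direct computation gives
\[
\gamma+2A(c)=2\big(g(a)-sa\big)-h\,(bf'-2f)+(s-c_k)\frac{x_1}\vep .
\]
The last two terms tend to zero, because $0\le bf'-2f\le bf'$. If $s>0$, the first term equals $-2\operatorname{sign}(a)A(s)$. If $s\le0$, it is $O(1/k)$. So $\gamma\to0$ when $c\le0$. When $c>0$, we get $\gamma\to0$ on the first sheet and $\gamma\to-4A(c)$ on the second. This is (ii).

The surfaces $L_U$ belong to one family definable in the real exponential field, which is o-minimal \cite{W}. Hence the finite fibers of their projections to the six coordinate planes have uniformly bounded cardinality \cite[Chapter 3]{D}. Almost every fiber is discrete by Sard's theorem, and therefore finite. The area formula gives (iv).
\end{proof}

Near $c=-1$, the two arms of each cross-section are separated by a distance which does not depend on $\vep$.

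\begin{lem}\label{lem:gap}
Let $w=y_2+40x_2$. At the points of $L_U$ with $-2\le s\le-1/2$, we have $|w|\ge1/(12k)$.
\end{lem}

\begin{proof}
By \eqref{grad}, $w=hf'+(30+10s)b$. Both terms have the sign of $b$, so $|w|\ge h|f'|+10|b|$. If $\rho\ge1/2$, then $h|f'|\ge1/(12k)$ by \eqref{wake}. If $\rho<1/2$, then
$\frac12\le|h'|f\le3kK\,2^{1-K}e^{K|b|}$,
which forces $|b|\ge1/2$ for large $K$.
\end{proof}

\section{Evolution Equations and Local Estimates}

Consider a Lagrangian mean curvature flow $F$ in a Calabi--Yau surface. Let $\Box=\pl_t-\Delta$, where $\Delta$ is now the Laplacian of the evolving surface and $\pl_t$ is taken along normal trajectories. Recall that $H=J\nabla\theta$ and $\Box\theta=0$; see \cite{S,TY}. For an ambient function $\psi$ we have $\Box\psi=-\tr_L\bar\nabla^2\psi$.

If $d\sigma=-2\omega$, then $F^*\sigma+2\theta\,dt$ is a closed form on spacetime. A primitive $\beta$ of it satisfies $\pl_t\beta=\sigma(H)+2\theta$, and hence
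\begin{equation}\label{beta}
\Box\beta=2\theta-\tr_L\bar\nabla\sigma .
\end{equation}
For the form $\sigma$ of Section~2 and the Euclidean metric, the last term vanishes.

\begin{defn}\label{def:eta}
Let $U$ be given by \eqref{model}, let $D=\{x\in\BR^2:|x|\le k^3\}$, and let $\eta>0$. An \emph{$\eta$-flow from $U$} consists of the following.
\begin{enumerate}
\item[(a)] A Calabi--Yau structure on $\{|z|<1/\eta\}$ with K\"ahler form $\omega$, whose metric and holomorphic volume form are $\eta$-close in $C^1$ to the Euclidean ones.
\item[(b)] A smooth mean curvature flow $L_t$, $0\le t\le22$, of oriented Lagrangian surfaces in this ball, with properly immersed spacetime track. It has a real-valued phase with $|\theta|\le\pi$, and $F^*\sigma+2\theta\,dt$ has a primitive $\beta$.
\item[(c)] A smooth function $V$ with $\|V-U\|_{C^2(D)}\le\eta$, such that the part of $L_0$ over $D$ is the oriented graph $L_V$, and $\beta=2V-x\cdot DV$ there.
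\end{enumerate}
\end{defn}

\noindent\textbf{Standing assumption.} In Sections 3--5 we consider, for each $k$, an $\eta_k$-flow from the model potential with parameters $k$ and $\vep_k$. Here $\vep_k$ is sufficiently small depending on $k$, and $\eta_k$ is sufficiently small depending on $k$ and $\vep_k$. We omit the index $k$ from $L_t$.

\medskip
With these choices, Lemmas \ref{lem:phase} and \ref{lem:initial} apply to $L_0$ up to errors $o(1)$, and Lemma~\ref{lem:gap} applies with the bound $1/(13k)$. Lengths of ambient vectors and ambient distances are Euclidean. In a ball of radius at most $k^3$ about any point under consideration, taken as the origin, the function
\[
\psi=|z|^2+5t
\]
satisfies $\Box\psi>0$. The maximum principle gives the next lemma.

\begin{lem}\label{lem:max}
\begin{enumerate}
\item[(i)] If $L_{t_0}$ misses a ball of radius $d$, then for $t\ge t_0$ the surface $L_t$ misses the concentric ball of radius $(d^2-5(t-t_0))_+^{1/2}$.
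\item[(ii)] Let $e,C\ge0$. Suppose that in $B_R$ we have $\Box\vph\le e$ and $\vph\le m+C$, and that $\vph\le m$ at $t=0$. Then $\vph\le m+et+C\psi/R^2$ in $B_R$.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:pointwise}
Let $c_k\to c\in[-1,19/20]$. Center at $c_k$, and define $\gamma$ on the flow by \eqref{gamma}. For each fixed $R$, uniformly on $L_t\cap B_R$ for $0\le t\le22$,
\begin{enumerate}
\item[(i)] $x_1\to0$ and $\dist(\,\cdot\,,\CC_c)\le\sqrt{5t}+o(1)<11$;
\item[(ii)] $-o(1)\le\theta\le\theta_*+o(1)$;
\item[(iii)] $\gamma-2\big(t-T(c)\big)\theta\to0$;
\item[(iv)] the area of $L_t\cap B_R$ is bounded.
\end{enumerate}
\end{prop}

\begin{proof}
The distance bound follows from Lemma~\ref{lem:max}(i). For the other assertions in (i) and (ii), apply Lemma~\ref{lem:max}(ii) on a larger ball $B_{R'}$ to $\pm x_1$ and $\pm\theta$, with $C=R'$ and $C=2\pi$ respectively. Let $k\to\infty$ and then $R'\to\infty$.

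For (iv), put $\phi=R'^2-\psi$ with $R'^2\ge220$. Then $\Box\phi\le0$, and $\phi\ge R'^2/4$ in $B_{R'/2}$. The function $\phi_+^3$ is a subsolution, so $\int_{L_t}\phi_+^3$ is nonincreasing. Now use Lemma~\ref{lem:initial}(iv).

For (iii) we first need a bound on $\gamma$. We have $\Box\gamma=2\theta+o(1)$ by \eqref{beta}, and $|\nabla\gamma|\le(1+o(1))|z|$. Where $\phi>0$ and $\pm\gamma>0$, it follows that
\[
\Box(\pm\phi\gamma)\le\phi\,|\Box\gamma|+2|\nabla\phi|\,|\nabla\gamma|\le12R'^2 .
\]
Hence $\phi|\gamma|\le R'^2\big(\sup_{L_0\cap B_{R'}}|\gamma|+12t\big)$. By Lemma~\ref{lem:initial}(ii), for large $k$ this bounds $|\gamma|$ in $B_{R'/2}$ by a constant independent of $R'$.

The function $\gamma-2(t-T(c))\theta$ is therefore bounded in $B_{R'/2}$ independently of $R'$. It tends to zero at $t=0$, and so does its image under $\Box$ at all times. Apply Lemma~\ref{lem:max}(ii) as before.
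\end{proof}

\section{The Limiting Cross-Sections}

Let $c_k\to c\in[-1,19/20]$ and $t_k\to t\in[0,22]$, and assume that
\[
\tau=t-T(c)\ne0 .
\]
Center at $c_k$. Let $\Sigma_k$ be an open and closed part of the immersed surface $L_{t_k}\cap B_k$. Lift it to $\BC^2\times\BR$ by the function $\Theta=\gamma/(2\tau)$. By Proposition~\ref{prop:pointwise}, $\Theta-\theta\to0$ locally uniformly. Moreover $|\nabla\Theta|$ is locally uniformly bounded, which we do not know for $|\nabla\theta|$.

After passing to a subsequence, the lifted surfaces converge locally in the Hausdorff sense to a closed, possibly empty, set $Z$. We call $Z$ a \emph{limit set}. Unless a part $\Sigma_k$ is specified, we take the whole surface.

\begin{prop}\label{prop:limit}
The set $Z$ lies in $\{x_1=0\}$ and is invariant under translation in $y_1$. Its cross-section is a union of complete orbits of the system
\begin{equation}\label{ode}
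x_2'=\sin\Theta,\qquad y_2'=-\cos\Theta,\qquad
\Theta'=\frac{x_2\cos\Theta+y_2\sin\Theta}{2\tau}.
\end{equation}
\end{prop}

\begin{proof}
Push the area measure of $\Sigma_k$ forward to $\BC^2\times\BR$. By Proposition~\ref{prop:pointwise}(iv), a subsequence of these measures converges to a Radon measure $\nu$.

\emph{Step 1.~The support of $\nu$ is $Z$.}
Let $P$ be a point of $\Sigma_k$ in a fixed ball. For $r\le1/2$, let $m(r)$ be the area of the set $E_r$ of points whose lifts are within distance $r$ of the lift of $P$. On $E_r$, the constant form $\re(e^{-i\Theta(P)}\Omega_0)$ is at least half the area form. Fill each boundary curve of $E_r$ by a cone and apply Stokes' theorem. Together with the coarea formula, this gives
\[
m(r)\le C\operatorname{length}(\pl E_r)^2\le C'm'(r)^2
\]
for almost every $r$, with constants independent of $k$. Since $m(r)>0$, we get $m(r)\ge r^2/(4C')$. Hence $Z\subset\operatorname{supp}\nu$. The reverse inclusion is clear.

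\emph{Step 2.~Invariance of $\nu$.}
Regard a two-form on $\Sigma_k$ as a measure on $\BC^2\times\BR$, and test it against $\vph\in C_c^\infty(\BC^2\times\BR)$. If $\ell$ is a linear function on $\BC^2$, then
\[
\int_{\Sigma_k}\vph\,dx_1\wedge d\ell=-\int_{\Sigma_k}x_1\,d\vph\wedge d\ell\longrightarrow0 .
\]
The Lagrangian condition then gives $dx_2\wedge dy_2\rightharpoonup0$. Since $\Omega_0=dx_1\wedge dz_2+i\,dy_1\wedge dz_2$ converges to $e^{i\Theta}\nu$, we obtain
\[
dy_1\wedge dz_2\rightharpoonup(\sin\Theta-i\cos\Theta)\,\nu .
\]
Finally, $2\tau\,d\Theta=\sigma$ on $\Sigma_k$, so
\[
d\Theta\wedge dz_2\rightharpoonup0,\qquad
dy_1\wedge d\Theta\rightharpoonup\frac{x_2\cos\Theta+y_2\sin\Theta}{2\tau}\,\nu .
\]
Let $X$ be the vector field \eqref{ode}. Passing to the limit in the identities $\int_{\Sigma_k}dy_1\wedge d\vph=0$ and $\int_{\Sigma_k}d\vph\wedge dz_2=0$ gives
\[
\int X\vph\,d\nu=0,\qquad \int e^{i\Theta}\,\pl_{y_1}\vph\,d\nu=0 .
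\]
In the second identity we may replace $\vph$ by $e^{-i\Theta}\vph$. Both $X$ and $\pl_{y_1}$ are complete vector fields, so $\nu$ is invariant under their flows. The same is then true of its support.
\end{proof}

Fix the interval $I=[1/100,\,2/100]$. It has distance at least $1/100$ from both $0$ and $\alpha(c)$. We identify $\CC_c$ with its cross-section, a pair of lines in the $z_2$-plane.

\begin{lem}\label{lem:orbits}
Each orbit in $Z$ is of one of two kinds.
\begin{itemize}
\item \emph{Straight:} it is one of the two lines of $\CC_c$, with $\Theta\equiv0$ or $\Theta\equiv\alpha$.
\item \emph{Bent:} $\Theta$ is strictly monotone along it, with range $(0,\alpha)$. This occurs only if $\tau>0$.
\end{itemize}
There are absolute constants $R_0,d_0>0$ with the following properties. On a bent orbit, $\Theta\in I$ only where $|z_2|\le R_0$. If $\tau\ge1$, a bent orbit has a point at distance at least $d_0$ from $\CC_c$.
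\end{lem}

\begin{proof}
On $Z$ we have $0\le\Theta\le\theta_*<\pi$ and $\dist(z_2,\CC_c)\le11$. Differentiating \eqref{ode} shows that $\Theta'e^{|z_2|^2/(4\tau)}$ is constant along an orbit.

If this constant is zero, the orbit is a line through the origin, so it is straight. If it is not zero and $\tau<0$, then $|\Theta'|$ has a positive lower bound, which is impossible. If it is not zero and $\tau>0$, then $\Theta$ is strictly monotone and has a limit at each end. Each limit is an asymptotic direction of a curve within distance $11$ of $\CC_c$, so it equals $0$ or $\alpha$. The orbit is then bent.

Let $P$ be a point of a bent orbit with $\Theta\in I$. The signed distances to the two lines have derivatives $\sin\Theta$ and $\sin(\Theta-\alpha)$. In one direction from $P$ the first has absolute value at least $\sin(1/100)$. In the other direction the second does. So within arclength $l=23/\sin(1/100)$ of $P$, the orbit leaves the $11$-neighborhood of each line. When it does, it lies in the $11$-neighborhood of the other line. Hence $P$ is within $l+11$ of both lines. They meet at an angle between $1/25$ and $\pi/2$, and this gives $R_0$.

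If $\tau\ge1$, then $|\Theta'|\le R_0/2$ where $\Theta\in I$. So $\Theta\in I$ along an arc of length at least $1/(50R_0)$. On this arc both signed distances are monotone, with rate at least $\sin(1/100)$. This gives $d_0$.
\end{proof}

Say that the $k$-th flow is \emph{open at $(c,t)$} if $L_t$ has a point with
\[
\theta\in I,\qquad |x_1|\le1,\qquad |y_1-c/\vep|\le1,\qquad |z_2|\le R_0+1 .
\]
Proposition~\ref{prop:limit} and Lemma~\ref{lem:orbits} have two consequences when $t\neq T(c)$.
\begin{enumerate}
\item[(O1)] If the flows are open at $(c_k,t)$, then the limit set contains a bent orbit.
\item[(O2)] If a limit set contains a bent orbit and $|c_k'-c_k|\le\vep_k$, then along the subsequence the flows are open at $(c_k',t)$ for large $k$.
\end{enumerate}

\section{Finite-Time Singularities}

\begin{thm}\label{thm:local}
There are $k$, $\vep$ and $\eta$ such that the conclusion of Lemma~\ref{lem:phase} holds and there is no $\eta$-flow from $U$.
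\end{thm}

\begin{proof}
Suppose not. Then there is a sequence as in the standing assumption. We pass to subsequences freely.

\emph{Step 1.~The flow does not leave the segment.}
Let
\[
Q_0=\{|x|\le R_1,\ -1\le\vep y_1\le19/20,\ |y_2|\le1\}.
\]
On $\CC_c$ we have $|x|\le2|y_2|$. By Proposition~\ref{prop:pointwise}(i), we can fix $R_1$ so that for large $k$ the flow never meets the face $|x|=R_1$ of $Q_0$. The projection of $L_t\cap Q_0$ to the rectangle in the $y$-plane therefore has a degree, which is independent of $t$.

At $t=0$, take the value $y=DV(x)$ at the point where $b=0$, $a>1$ and $g'(a)=1/2$. By Lemma~\ref{lem:initial}(iii), every preimage of this value has negative Jacobian. So the degree is nonzero. In particular, $L_{22}$ has a point with $|x|\le R_1$ and $y=(-1/\vep,0)$.

\emph{Step 2.~The flow is open at $(-1,22)$.}
Center at $-1$, and let $\delta=1/(13k)$. By Lemma~\ref{lem:gap}, $|w|\ge\delta$ on $L_0\cap B_{k^3}$. Put
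\[
G=w^2+\phi^2,\qquad \phi=\exp\Big(\sqrt{1+|z|^2}-k^3+\Lambda k^2t\Big),
\]
where $\Lambda$ is a large absolute constant. We claim that $G>\delta^2/4$ on the flow in $B_{k^3}$. This holds at $t=0$ and on $\pl B_{k^3}$.

At a first point where $G=\delta^2/4$, we have $\Box G\le0$ and $w\nabla w=-\phi\nabla\phi$. Note that $|\nabla\phi|\le2\phi$. If $|w|\ge\delta/4$, it follows that $|\nabla w|\le4\phi$. Otherwise $\phi\ge\delta/4$, and $|\nabla w|\le C\le C'k\phi$. In both cases
\[
\Box G=2\phi\,\Box\phi+2w\,\Box w-2|\nabla\phi|^2-2|\nabla w|^2\ge(2\Lambda-C)k^2\phi^2-C\eta_k ,
\]
with $C$ independent of $\Lambda$ and $k$. This is positive when $\Lambda$ is large and $\eta_k\ll e^{-2k^3}$. The claim follows.

For large $k$ we have $\phi<\delta/2$ on $B_k\times[0,22]$. So $w$ does not vanish on $L_{22}\cap B_k$, and the parts $\{w>0\}$ and $\{w<0\}$ are open and closed. By Step~1, one of them has a nonempty limit set, on which $w$ does not change sign. But $w$ changes sign on both lines of $\CC_{-1}$. Hence this limit set contains a bent orbit, and (O2) applies.

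\emph{Step 3.~The flow is open at $(9/10,22)$.}
Otherwise, along a subsequence, we can move from $-1$ to $9/10$ in steps of size at most $\vep_k$. We find $c_k,c_k'\in[-1,9/10]$ with $|c_k-c_k'|\le\vep_k$, such that the flow is open at $(c_k,22)$ but not at $(c_k',22)$. We may assume that $c_k\to c$, and $T(c)<21$ by \eqref{hills}. This contradicts (O1) and (O2).

\emph{Step 4.~The flow is not open at $(9/10,4)$.}
For a large fixed $R_2\ge R_0+1$, let
\[
Q=\{|x_1|\le1,\ 1/2\le\vep y_1\le19/20,\ |z_2|\le R_2\}.
\]
We claim that for large $k$ the flow has no point with $\theta\in I$ in $Q\times\{0\}$ or in $\pl Q\times[0,4]$. Suppose that there are such points $P_k$, at times $t_k\to t$. Center at $c_k=\vep_ky_1(P_k)\to c\in[1/2,19/20]$. There are four cases.
\begin{itemize}
\item The case $t_k=0$ is excluded by Lemma~\ref{lem:initial}(iii).
\item The case $|x_1(P_k)|=1$ is excluded by Proposition~\ref{prop:pointwise}(i).
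\item If $c_k$ equals $1/2$ or $19/20$, then $t<T(c)$ by \eqref{hills}. All orbits in the limit set are straight, so $\theta(P_k)$ cannot lie in $I$.
\item Suppose that $|z_2(P_k)|=R_2$. If $R_2$ is large, the ball of radius $200$ about $P_k$ meets only one of the two initial sheets. On that sheet $\theta=\theta_0+o(1)$, with $\theta_0\in\{0,\alpha(c)\}$. Lemma~\ref{lem:max}(ii) gives
\[
|\theta(P_k)-\theta_0|\le\frac{2\pi\cdot20}{200^2}+o(1)<\frac1{100},
\]
so again $\theta(P_k)\notin I$.
\end{itemize}
This proves the claim.

Now suppose that $\theta$ takes a value in $I$ somewhere in $Q\times[0,4]$. By properness there is a first time $t_0$ at which this happens. By the claim, $t_0>0$ and the point is interior to $Q$. In a small backward parabolic neighborhood of this point, $\theta$ lies strictly on one side of $I$ before time $t_0$, and it reaches $I$ at time $t_0$. This contradicts the strong maximum principle for $\Box\theta=0$. In particular, the flow is not open at $(9/10,4)$.

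\emph{Step 5.~Conclusion.}
Center at $c=9/10$. Choose times $4=t_0<t_1<\dots<t_m=22$ with $5(t_{j+1}-t_j)<d_0^2$. Choose one subsequence along which the limit sets $Z_j$ exist at all these times. By \eqref{hills}, $\tau\ge1$ at each of them.

By Step~4 and (O2), $Z_0$ has only straight orbits. Suppose that $Z_j$ has only straight orbits. Then $L_{t_j}$ is locally within $o(1)$ of $\CC_c$. By Lemma~\ref{lem:max}(i), $L_{t_{j+1}}$ is locally within $\sqrt{5(t_{j+1}-t_j)}+o(1)$ of $\CC_c$. This is less than $d_0$, so $Z_{j+1}$ has no bent orbit by Lemma~\ref{lem:orbits}.

By induction, $Z_m$ has no bent orbit. This contradicts Step~3 and (O1).
\end{proof}

\section{Entire Graphs and Calabi--Yau Surfaces}

Fix $U$, $D$ and $\eta$ as in Theorem~\ref{thm:local}, and write $r_0=k^3$ for the radius of $D$.

\begin{lem}\label{lem:extend}
Let $q$ be a quadratic form on $\BR^2$ with $\Delta q>0$. There is $\vph\in C_c^\infty(\BR^2)$ such that $\Delta(q+\vph)>0$ everywhere, and $q+\vph$ is within $\eta/2$ of $U$ in $C^2(D)$ up to an additive constant.
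\end{lem}

\begin{proof}
Mollify $U$ to obtain $V$ with $\|V-U\|_{C^2(D)}<\eta/2$ and $\Delta V>1$ on $\{|x|\le r_0+\frac12\}$. Let $\vph_1=\chi(V-q)$, where $\chi$ equals $1$ on this disc and is supported in $\{|x|<r_0+1\}$.

Choose $m\in C_c^\infty((r_0,\infty))$ which is nonnegative on $(r_0,r_0+1]$ and exceeds $\sup|\Delta\vph_1|$ on $[r_0+\frac12,r_0+1]$. By spreading its negative part over a long interval, we can also arrange that $m>-\Delta q$ and $\int m(r)\,r\,dr=0$. Then $\Delta\vph_2=m(|x|)$ has a compactly supported radial solution, and this solution is constant on $D$. Take $\vph=\vph_1+\vph_2$.
\end{proof}

\subsection{Entire graphs}

\begin{proof}[Proof of Theorem~\ref{thmA}]
First let $n=2$. Let $q$ be the quadratic part of $v$ at the origin, let $\vph$ be given by Lemma~\ref{lem:extend}, and put
\[
u_0(x)=v(x)+r^2\vph(x/r).
\]
For small $r$, this function is tame, satisfies $\inf\Delta u_0>0$, equals $v$ outside $B_\delta(0)$, and is $C^1$-close to $v$. Modulo affine functions, $r^{-2}u_0(rx)$ converges to $q+\vph$ in $C^2(D)$ as $r\to0$. Fix $r$ so small that the difference is less than $\eta/4$, that $rD\subset B_\delta(0)$, and that $22r^2<\delta$.

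Let $\tilde u_0$ be tame and sufficiently close to $u_0$ in $C^2(B_\delta(0))$. Suppose that its flow has bounded curvature on $[0,22r^2]$. Then the flow is proper, since its velocity is bounded. It remains Lagrangian by the computation in \cite{S} and the maximum principle, and $|\theta|\le\pi$ is preserved. The primitive $\beta$ exists because $\BR^2$ is simply connected. After a translation and a parabolic rescaling we obtain an $\eta$-flow from $U$. This contradicts Theorem~\ref{thm:local}.

For $n>2$, let $u_0$ be a two-dimensional example, with $\inf\theta=\theta_0>0$. Choose $\Lambda$ so that $(n-2)(\frac\pi2-\arctan\Lambda)<\theta_0$. Then
\[
u_0(x_1,x_2)+\frac\Lambda2(x_3^2+\dots+x_n^2)
\]
is tame and satisfies \eqref{super}. By uniqueness \cite{CY}, its flow is the product of the two-dimensional flow with a static plane. So it is singular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
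Let $\vph$ be given by Lemma~\ref{lem:extend} for $q=|x|^2/2$, and let $p_j=(j,0)$. Choose $r_j\to0$ so small that $r_j(D\cup\operatorname{supp}\vph)\subset B_{1/3}(0)$ for all $j\ge1$. The function
\[
u_0(x)=\frac{|x|^2}2+\sum_{j\ge1}r_j^2\,\vph\Big(\frac{x-p_j}{r_j}\Big)
\]
is smooth, has bounded Hessian, and satisfies $\inf\Delta u_0>0$.

Suppose that a flow as in the statement exists on $[0,t_0]$. Letting $R\to\infty$ in Lemma~\ref{lem:max}(ii) shows that $0\le\theta\le\pi$. Take $j$ with $22r_j^2<t_0$, and rescale by $1/r_j$ about the point of the graph over $p_j$, up to a translation in $y$. The result is an $\eta$-flow from $U$, which is impossible. Finally, the graphs of a smooth solution of \eqref{flow} form a proper flow with $|\theta|<\pi$.
\end{proof}

\subsection{Calabi--Yau surfaces}\label{sec:cy}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Normalize the holomorphic volume form so that $S$ has phase $\pi/2$. Choose a Darboux ball centered at a point of $S$, in which $S=\{y=x\}$ and the Calabi--Yau structure is standard at the origin. Let $\vph$ be given by Lemma~\ref{lem:extend} for $q=|x|^2/2$. Define $L$ by replacing $S$ in this ball with the graph of the gradient of
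\[
q(x)+r^2\vph(x/r).
\]
For small $r$, the surface $L$ is embedded and Hamiltonian isotopic to $S$. After rescaling by $1/r$, the ambient structure converges smoothly to the Euclidean one on compact sets. Since $\Delta(q+\vph)>0$, the phase of $L$ lies in $(0,\pi)$ for small $r$. So $L$ is almost calibrated.

On a fixed tubular neighborhood of $S$, the form $-2\omega$ has a primitive whose restriction to $S$ is exact. By adding an exact form, we may assume that it equals $\sigma$ near the center of the ball. It is exact on $L$, and on each graph $L'$ of $d\psi$ over $L$. For small $r$ and $\psi$, comparison with small geodesic spheres shows that the flow of $L'$ stays in the tubular neighborhood up to time $22r^2$, as long as it is smooth. Its phase stays in $(0,\pi)$.

If this flow were smooth on $[0,22r^2]$, the primitive $\beta$ would exist on the whole spacetime track, since it exists at $t=0$. Rescaling by $1/r$ would then give an $\eta$-flow from $U$. This contradicts Theorem~\ref{thm:local}.
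\end{proof}

We close by checking the stability hypothesis mentioned in the introduction. Normalize $\Omega$ so that $S$ has phase zero. Condition (7.1) of \cite{TY} asks that there be no graded connected sum $L_1\#L_2$, Hamiltonian isotopic to $L$, for which the interval between the phases of $\int_{L_1}\Omega$ and $\int_{L_2}\Omega$ lies in $(\inf_L\theta,\sup_L\theta)$. Conjecture 7.3 of \cite{TY} predicts that the flow of such an $L$ exists for all time.

Suppose that every period of $\re\Omega$ is an integer multiple of the area of $S$. The phases of our examples lie in $(-\pi/2,\pi/2)$. A decomposition violating (7.1) would therefore write the area of $S$ as a sum of two positive periods of $\re\Omega$, which is impossible. The assumption on the periods holds for $\BR^2/\BZ^2$ in $\BC^2/\BZ[i]^2$. It also holds, after hyperk\"ahler rotation, for a line on a smooth quartic surface with its Ricci-flat metric in the hyperplane class. In both cases the examples of Theorem~\ref{thmC} satisfy (7.1), and their flows become singular in finite time.

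\end{document}
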